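# Approximating the Hamming Distance of Grammar-Compressed Strings in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Equality of two grammar-compressed strings can be tested in polynomial time, but computing their Hamming distance is #P-complete (Lifshits, 2007). We show that the Hamming distance has a fully polynomial randomized approximation scheme (FPRAS). Previous algorithms take time exponential in the compressed size in the worst case. The proof adapts the level-by-level sketching of tensor network contractions to a setting where the sketches are random signed sums of string alignments.

## 1. Introduction

A *straight-line program* (SLP) is a grammar with rules A → BC and A → a that generates exactly one string. Let X, Y ∈ Σ^N be given by SLPs with n rules in total. The length N is at most 2ⁿ and can be exponential in n. Let Δ be the number of *mismatches*, that is, positions x with X[x] ≠ Y[x]. The notation Õ hides powers of log(nN/ε).

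### Previous results

- Deciding whether Δ = 0 takes polynomial time [Pla94, MSU97].
- Lifshits proved that computing Δ is #P-complete [Lif07].
- Abboud, Backurs, Bringmann and Künnemann computed Δ in time O(n^1.410 N^0.593) [ABBK17]. Ganesh, Kociumaka, Lincoln and Saha improved this to O(n√N) [GKLS22].
- Mismatches can be listed in time Õ(n + Δ) using [MSU97]. Combining this with uniform sampling gives a (1 ± ε)-approximation in time Õ(n + √N/ε).

Ganesh et al. ask whether approximation can circumvent the lower bounds for exact distance computation on compressed strings. Their approximation schemes, for edit distance and related measures, still take time N^Ω(1). For Hamming distance, this line of work leaves open whether approximation is possible in polynomial time. To my knowledge, no polynomial-time algorithm with any constant ratio was known.

### New results

**Theorem 1.** Given the two SLPs and 0 < ε < 1/2, a randomized algorithm returns a number in [(1−ε)Δ, (1+ε)Δ] with probability at least 3/4, in time

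$$\tilde O(n^6+n^4\varepsilon^{-2}).$$

More generally, let φ map positions to [0,1]. With O(ε⁻²) evaluations of φ, the algorithm estimates the sum of φ over all mismatches to within ±εΔ.

Since log N ≤ n, this is an FPRAS. It also gives an FPRAS for LZ77-compressed inputs, by the conversion of [Ryt03].

**Corollary 2.**

(a) For every metric ρ on Σ, given as a table, and every fixed integer α ≥ 1, the sum Σₓ ρ(X[x],Y[x])^α has an FPRAS. In particular, so do the ℓ₁ and ℓ₂ distances of grammar-compressed integer vectors.

(b) If Δ > 0, a mismatch can be sampled within total variation distance ε of uniform in time Õ(n⁶).

The exponents are not optimized, and the earlier bounds remain better when N is a small power of n.

Theorem 1 does not extend to the number of *agreeing* positions unless NP = RP. The reduction in [Lif06] produces binary strings that have a 1 in a common position exactly when a Subset Sum instance is solvable. Renaming the letter 0 in one string makes it NP-hard to decide whether the strings agree anywhere.

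### The idea

Heddes, Nunes, Givargis and Nicolau [HNGN26], building on [AKK+20], contract a tree-shaped tensor network one level at a time. They replace each huge intermediate result by a few random signed sums, which are sketched again at the next level. Each level then contributes an error factor close to 1, so the error does not grow exponentially. Their final error is additive, relative to a product of norms, while we need relative error.

We apply this scheme to weighted lists of *alignments*, meaning pairs of substrings to be compared. At each level the alignments are split into shorter ones, and the list must be shortened again. Subsampling alone can lose a rare alignment that carries most of the mismatches. Three ingredients repair this.

1. **Signed sums of shifts (Section 3).** A random signed sum of the shifts of M nearby alignments is again one alignment, so it can be sketched recursively. Up to logarithmic factors, it costs at least as much as the worst of the M alignments, and at most √M times as much. Adding a few such sums to the sample prevents underestimation. When the M costs are comparable, it changes the total very little.
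2. **A library of mismatches (Section 4).** To group alignments by cost, we predict their costs from mismatches seen earlier. A packing lemma shows that the predictor needs only Õ(n²) corrections.
3. **Learning from overestimates (Sections 5 and 6).** An overestimate leads us to a badly predicted alignment and supplies the data needed to correct it.

Level-by-level sampling also underlies the recent FPRAS for total variation distance between mixtures [BCFM26]. That method uses explicit feature vectors of polynomial dimension, which we do not have here.

Besides standard concentration inequalities, we use one external result.

**Balancing [Ryt03].** An SLP with n rules for a string of length N can be converted in time O(n log N) into one with O(n log N) rules and depth O(log N).

We assume this has been done, so any symbol can be read in time Õ(1).

## 2. Alignments and their costs

Assume N ≥ 2. For a sufficiently large integer constant c, put

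$$h=\lceil\log_2N\rceil,\qquad d=c\lceil\log_2(nN/\varepsilon)\rceil,\qquad \tau=2^{-d},\qquad G=d2^h .$$

Then h < d and τG ≤ 1. We also fix

$$k_0=120d^3,\quad \theta=k_0^{-2},\quad K=\frac{2d}{\theta},\quad \gamma=\frac{\theta}{8d},\quad \kappa=\frac{16d^2}{\gamma},\quad M=\Big(\frac{256Kd^4\kappa}{\gamma}\Big)^2 .$$

The numbers k₀, 1/θ, K, 1/γ, κ and M are integers of size d^O(1).

Let W be the string indexed by ℤ that has X on [0,N), Y on [2G, 2G+N), and a new blank symbol elsewhere.

At *level* ℓ ∈ {0,…,h}, write L = 2^ℓ. Let T = T_ℓ be the sum of d independent uniform elements of {0,…,L−1}. Its distribution is a discrete B-spline, which splits exactly and tolerates translations. For A ⊆ ℤ and integers p, δ, put

$$m_p(A)=\Pr[p+T\in A],\qquad E_\delta=\{x:W(x)\ne W(x+\delta)\}.$$

An *alignment* at level ℓ is a pair I = (p,q) of integers. Its *shift* is δ = q−p and its *cost* is

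$$D(I)=D_\ell(p,q)=\tau+\Pr[W(p+T)\ne W(q+T)]=\tau+m_p(E_\delta)=\tau+m_q(E_{-\delta}).$$

The *window* of p is the substring of W on [p, p+d(L−1)]. The cost depends only on the windows of p and q. It lies in [τ,2], is symmetric, and satisfies the triangle inequality. At level 0 it can be computed by reading two symbols.

**Lemma 3.**

(a) *Splitting.* Let β_j = 2^(−d)·binom(d,j). For ℓ ≥ 1,

$$D_\ell(p,q)=\sum_{j=0}^d\beta_j\,D_{\ell-1}(p+jL/2,\;q+jL/2).$$

(b) *Translation.* If |u| ≤ L/2, then m_{p+u}(A) ≤ d·m_p(A) + τ for every A. Consequently D(p+u,q+u) ≤ d·D(p,q).

(c) *Relocation.* There is a set of Õ(n) *anchors* such that, given p and ℓ, we can find in time Õ(1) a position within dL of an anchor that has the same window as p.

*Proof.* (a) Separate the top bit of each summand. This writes T_ℓ as (L/2)·Bin(d,1/2) + T_{ℓ−1}, with independent terms.

(b) Call a summand of T *movable* if adding u keeps it in {0,…,L−1}. The probability that no summand is movable is at most τ. For each i, the event "summand i is movable and p+u+T ∈ A" has probability at most m_p(A), because adding u to that summand is injective. A union bound gives the first claim. The second follows since d ≥ 2.

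(c) This is the string attractor argument [KP18]. Take 0, N, 2G and 2G+N as anchors. For each nonterminal, fix one occurrence in the parse trees and add the position where its second child starts. For a rule A → a, add the position of the letter.

An entirely blank window can be moved to −dL. A partly blank window is already near one of the first four anchors. Any other window lies inside X or Y. Descend to the lowest parse-tree node containing it, and move it to the fixed occurrence of that nonterminal. There it contains an anchor. ∎

The alignments on the right of (a) are the *children* of (p,q). An alignment is *normal* if both coordinates are within dL of an anchor.

A *Q-box* at level ℓ is the set of alignments with a given value of (⌊pQ/L⌋, ⌊qQ/L⌋). Within a Q-box, corresponding coordinates differ by less than L/Q and shifts differ by less than 2L/Q. The normal alignments occupy Õ(n²Q²) boxes.

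For alignments I₁, I₂, …, we write I_i = (p_i,q_i) and δ_i = q_i − p_i.

**Lemma 4 (chains).** Let I₁,…,I_k lie in one Q-box and have cost at most r. Let u be a sum of s numbers of the form δ_i − δ_j, where 1 ≤ s ≤ Q/6. Then D(p₁,p₁+u) and D(q₁,q₁+u) are at most 2sdr.

*Proof.* Walk from p₁ to p₁+u in s steps. Every point visited is within (2s+1)L/Q ≤ L/2 of every p_i. For a step x′ = x + δ_i − δ_j, we have x + δ_i = x′ + δ_j. Hence Lemma 3(b) gives

$$D(x,x')\le D(x,x+\delta_i)+D(x',x'+\delta_j)\le 2dr.$$

Sum over the steps. The claim for q₁ is symmetric. ∎

## 3. Signed sums of shifts

Let I₁,…,I_M lie in one 12M-box, and put η_j = δ_j − δ₁. Draw b, b′ ∈ {0,1}^M independently and uniformly. The resulting *sketch* is the alignment

$$S=\Big(p_1,\;q_1+\sum_{j=1}^M(b_j-b'_j)\eta_j\Big).$$

**Lemma 5.** Let r = max_j D(I_j).

(a) With probability at least 1/2, r ≤ 2d(D(I₁) + D(S)).

(b) With probability at least 1 − 2e^(−d), D(S) ≤ 7d√(Md)·r.

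*Proof.* (a) Choose j with D(I_j) = r, and fix all bits except b_j. The two possible sketches are S₀ = (p₁,y) and S₁ = (p₁,y+η_j), for some y. Put u = p_j − p₁ and v = u + η_j. Both have absolute value at most L/2. Consider the positions

$$p_j=p_1+u,\qquad y+v,\qquad p_1+v,\qquad q_1+v=q_j .$$

Up to order, the three consecutive pairs are the translates of S₁ by u, of S₀ by v, and of I₁ by v. Thus r ≤ d(D(S₁) + D(S₀) + D(I₁)). The more costly of S₀ and S₁ satisfies the claim.

(b) The sum σ(b) = Σ b_jη_j takes at most L/6 + 1 ≤ e^d values. So it is constant on some set F ⊆ {0,1}^M of density at least e^(−d).

Let f(b) be the Hamming distance from b to F. By McDiarmid's inequality, each of the events f ≥ 𝔼f + t and f ≤ 𝔼f − t has probability at most exp(−2t²/M). Since f vanishes on F, the lower tail gives 𝔼f ≤ √(Md/2). The upper tail then gives f ≤ √(2Md) with probability at least 1 − e^(−d).

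Suppose this holds for both b and b′, and compare each with a nearest point of F. The common value of σ on F cancels. So σ(b) − σ(b′) equals a sum of at most min(2M, 3√(Md)) terms ±η_j. Lemma 4 and the triangle inequality give D(S) ≤ r + 6d√(Md)·r. ∎

The algorithm never has to find the short representation in (b).

## 4. Predicting costs

Call a 6d-box a *coarse box*. Let J = (p,q) have shift δ, and let I be an alignment with shift δ′ in the same coarse box. Define two sets of offsets:

$$O_1(J,I)=\{t:p+t\in E_\delta\cap E_{\delta'}\},\qquad O_2(J,I)=\{t:q+t\in E_{-\delta}\cap E_{-\delta'}\}.$$

They describe the mismatches of J whose first, respectively second, endpoint is also mismatched under the shift of I. Their *overlaps* are o_e(J,I) = Pr[T ∈ O_e(J,I)] for e = 1,2. Lemma 3(b) gives

$$o_e(J,I)\le d\,D(I).\tag{1}$$

**Lemma 6 (packing).** Let I₁,…,I_k lie in one coarse box, with costs in [r,2r], where r ≥ τ/θ. If o_e(I_i,I_j) ≤ 12θr for all i < j and e = 1,2, then k < 2k₀.

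*Proof.* We first find two small sets that cover all the mismatches, by ball growing as in [LR99].

Let B_s be the set of sums of s numbers of the form δ_i − δ_j. These sets are nested, and B_d ⊆ (−L/3, L/3). Thus |B_d| ≤ 2^h < (4/3)^(d−1). So some s with 1 ≤ s < d has |B_{s+1}| ≤ (4/3)|B_s|. Put B = B_s and define

- C₁ = {x : W(x+u) ≠ W(x) for at least a third of all u ∈ B},
- C₂ = {y : W(y−δ₁+u) ≠ W(y) for at least a third of all u ∈ B}.

For u ∈ B, Lemma 4 gives D(p₁,p₁+u) ≤ 4d²r, and hence D(q₁,p₁+u) ≤ 4d²r + 2r. By Markov's inequality,

$$m_{p_1}(C_1)\le13d^2r,\qquad m_{q_1}(C_2)\le13d^2r.\tag{2}$$

Suppose x ∉ C₁ and y = x + δ_i ∉ C₂. Then W equals W(x) on more than two thirds of x + B. It equals W(y) on more than two thirds of x + δ_i − δ₁ + B. Both sets lie in x + B_{s+1}, which has at most (4/3)|B| elements. The two majorities therefore intersect, and W(x) = W(y).

So every x ∈ E_{δ_i} has x ∈ C₁ or x + δ_i ∈ C₂. It follows that

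$$m_{p_i}(E_{\delta_i}\cap C_1)+m_{q_i}(E_{-\delta_i}\cap C_2)\ge r-\tau\ge r/2 .$$

Assume k ≥ 2k₀. Then one of the two terms is at least r/4 for k₀ indices i. Suppose it is the first. The other case is identical, with q₁, E_{−δ_i} and C₂ in place of p₁, E_{δ_i} and C₁.

For these indices put F_i = E_{δ_i} ∩ C₁. Lemma 3(b) gives

$$m_{p_1}(F_i)\ge\frac{r/4-\tau}{d}\ge\frac r{8d},\qquad m_{p_1}(F_i\cap F_j)\le12d\theta r+\tau\le13d\theta r\quad(i<j).$$

By the Bonferroni inequality,

$$m_{p_1}(C_1)\ge \frac{k_0r}{8d}-\frac{k_0^2}{2}\cdot13d\theta r=15d^2r-6.5dr>13d^2r.$$

This contradicts (2). ∎

A *record* (J,U,μ) consists of an alignment J, a number U, and a measure μ on ℤ with at most 8d/θ² atoms. It is *valid* if

- D(J)/2 ≤ U ≤ 2D(J), and
- |μ(O_e(J,I)) − o_e(J,I)| ≤ θD(J) for every I in the coarse box of J and e = 1,2.

The algorithm keeps an initially empty *library* of records of normal alignments. It defines the *prediction*

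$$P(I)=\max\Big\{\tau,\ \max_{(J,U,\mu),\,e}\frac{\mu(O_e(J,I))-2\theta U}{d}\Big\},$$

where the inner maximum is over e = 1,2 and the records at the level of I and in its coarse box.

The library is *sound* if all its records are valid and each of their alignments J satisfied D(J) > K·P(J) just before its insertion.

**Lemma 7.** A sound library has Õ(n²) records. It satisfies τ ≤ P(I) ≤ D(I) for every I, and P(I) can be computed in time Õ(1).

*Proof.* Validity gives μ(O_e) − 2θU ≤ o_e. So P(I) ≤ D(I) by (1).

Fix a level, a coarse box and a range [r,2r]. List the recorded alignments in this box with cost in this range, in order of insertion. If there is one, then 2r > Kτ, so r ≥ τ/θ.

Suppose (J,U,μ) precedes I in this list. When I was inserted, dP(I) < dD(I)/K ≤ θr. Hence

$$o_e(J,I)\le\mu(O_e(J,I))+\theta D(J)\le\theta r+2\theta U+\theta D(J)\le11\theta r .$$

By Lemma 6, the list has fewer than 2k₀ entries. Since d+1 ranges cover [τ,2], each coarse box holds Õ(1) records. The normal alignments of all levels occupy Õ(n²) coarse boxes.

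Finally, testing whether an atom lies in O_e(J,I) takes a constant number of reads of W. ∎

## 5. The recursive sketch

The procedure **Run(I)** takes an alignment I = (p,q) at level ℓ. It maintains a list of *items*, which are alignments with positive weights. Some items are *marked* with an integer offset. The initial list consists of I, with weight 1 and offset 0.

The following three steps move the list down one level. Repeat them until it reaches level 0.

1. **Split.** Replace each item of weight w by its children, with weights wβ_j, and relocate them to normal alignments. If the parent is at a level with parameter L and has offset t, its j-th child gets offset t + jL/2. Children of unmarked items are unmarked.

2. **Group.** Group the items by their 12M-box, by ⌊log₂ w⌋ and by ⌊log₂ P⌋. Divide each group into *batches* of M items and fewer than M leftovers. Keep the leftovers.

3. **Compress.** Replace each batch I₁,…,I_M, whose largest weight is w\*, by two kinds of items.
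   - *Samples.* Divide the batch into blocks of 8d items. From each block independently keep one uniformly random item, with its offset if it has one, and multiply its weight by 8d.
   - *Guards.* Add I₁ and d independent sketches of the batch. Each is unmarked and has weight 2dκw\*.

The *trace* of the run is the set of all normal alignments produced in step 1. They all have level less than ℓ.

At level 0, compute U = Σ w·D over the list. Define a measure ν by placing mass w at t for each marked item, of weight w and offset t, whose two symbols differ. Draw 8d/θ² independent samples proportionally to ν, and let μ divide the total mass of ν equally among them. If ν = 0, put μ = 0. Return the record (I,U,μ) and the trace.

**Lemma 8.** Suppose the library is sound. Then Run(I) takes time Õ(n²), and its trace has size Õ(n²). Except with probability Õ(n²)·2^(−d/2), both of the following hold.

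(a) U ≥ e^(−θ)D(I).

(b) If every J in the trace satisfies D(J) ≤ 4K·P(J), then U ≤ e^θ D(I) and the returned record is valid.

*Proof.* **Size and time.** All weights lie between 2^(−dh) and (2dκ)^h and have Õ(1) bits. Predictions lie in [τ,2]. So there are Õ(n²) groups at each level, and Õ(n²) leftovers.

A batch is replaced by M/(8d) + d + 1 ≤ M/(4d) items. Splitting multiplies the length of the list by d+1 ≤ 2d. Thus one round turns a list of length s into one of length at most s/2 + Õ(n²). With Lemmas 3(c) and 7, this proves the bounds on size and time.

**Quantities to track.** A marked item with offset t has the same windows as (p+t,q+t) at its level. This follows by induction, because the windows of a child lie inside those of its parent.

Let 𝒪 be the family of sets O_e(I,I′), with I′ in the coarse box of I. Such a set depends only on e and the shift of I′, so |𝒪| ≤ 2^(h+2). For O ∈ 𝒪 and an item at level ℓ′, define

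$$f_O=\begin{cases}\Pr[t+T_{\ell'}\in O]&\text{if the item is marked with offset }t,\\ 0&\text{if it is unmarked.}\end{cases}$$

Every t ∈ O satisfies W(p+t) ≠ W(q+t). Therefore 0 ≤ f_O ≤ D on every item.

Splitting preserves both Z = Σ w·D and Σ w·f_O. Their initial values are D(I) and Pr[T_ℓ ∈ O]. Their final values are U and ν(O).

**One batch.** Condition on everything before the batch is compressed. Let z be its total weighted cost, let r be its largest cost, and put a = w\*r.

Let f be D or one of the functions f_O. The samples give an unbiased estimate of Σ w·f over the batch. This estimate is a sum of independent terms in [0, 8da], with variance at most 8daz. By Bernstein's inequality, with probability at least 1 − 2e^(−d) its error is at most

$$4d\sqrt{az}+6d^2a\le\gamma z+\kappa a.\tag{3}$$

Let g be the total weighted cost of the guards. By Lemma 5, except with probability 2^(−d) + 2de^(−d),

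$$\kappa a\le g\le2d\kappa\big(1+7d^2\sqrt{Md}\big)a\le16d^4\kappa\sqrt M\,a.\tag{4}$$

For large c, the probability that (4) fails, or that (3) fails for some f, is at most 2^(−d/2). Assume from now on that no batch fails.

**Proof of (a).** By (3) and (4), the items replacing a batch have weighted cost at least

$$(z-\gamma z-\kappa a)+\kappa a=(1-\gamma)z.$$

Hence U ≥ (1−γ)^h D(I) ≥ e^(−θ)D(I).

**Proof of (b).** Now every alignment in a batch satisfies P ≤ D ≤ 4KP. Predictions within a batch agree up to a factor of 2, so every cost in it is at least r/(8K). Every weight is at least w\*/2. Therefore z ≥ Ma/(16K). By (4) and the choice of M,

$$\kappa a\le g\le\frac{256Kd^4\kappa}{\sqrt M}\,z=\gamma z .$$

So compression increases Z by a factor of at most 1 + 3γ at each level. Thus Z ≤ e^θ D(I) ≤ 2D(I) throughout, which gives the bound on U.

By (3), each level changes Σ w·f_O by at most 2γZ. Hence, for every O ∈ 𝒪,

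$$|\nu(O)-\Pr[T_\ell\in O]|\le4\gamma h\,D(I)\le\theta D(I)/2 .$$

The total mass of ν is at most U. By Hoeffding's inequality, the final sampling step gives |μ(O) − ν(O)| ≤ θU/4 for all O ∈ 𝒪, except with probability 2|𝒪|e^(−d) ≤ 2^(−d/2). We include this event among the failures. Since θU/4 ≤ θD(I)/2, these bounds and (a) show that the record is valid. ∎

## 6. Learning from overestimates

Lemma 8(a) does not require accurate predictions. We can therefore use it to certify the hypothesis of Lemma 8(b).

The procedure **Estimate(I)** works as follows. Every run uses fresh randomness, and the library persists between calls.

1. Execute Run(I), and call this run *current*.
2. For each J in the trace of the current run, execute Run(J) and obtain its value U_J. If some J has U_J > 2K·P(J), make that run current and repeat step 2.
3. If the current run is the one from step 1, return its value U. Otherwise insert its record into the library and go to step 1.

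**Proposition 9.** Any k = O(d²ε⁻²) adaptively chosen calls to Estimate take total time Õ((k+n²)n⁴). With probability at least 1 − ε/10, every call on an alignment I returns a value between e^(−θ)D(I) and e^θ D(I).

*Proof.* Consider the execution up to the first run, if any, for which the conclusions of Lemma 8 fail. We show by induction that the library stays sound.

When step 3 is reached, every J in the current trace has U_J ≤ 2K·P(J). By Lemma 8(a),

$$D(J)\le2U_J\le4K\,P(J).$$

The library has not changed since the current run was executed, so Lemma 8(b) applies to that run. Its record is valid, and its value is within a factor e^θ of the true cost. In particular, a returned answer is correct.

If instead its record (J,U,μ) is inserted, the run became current in step 2. Then J is normal, and 2D(J) ≥ U > 2K·P(J). So the insertion preserves soundness.

By Lemma 7 there are Õ(n²) insertions in total. Hence step 1 is executed k + Õ(n²) times. After each execution, step 2 is performed at most h+1 times, because the level of the current run strictly decreases. Each performance consists of Õ(n²) runs, each taking time Õ(n²).

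We abort if the resulting time bound is exceeded, so that the bound always holds. A union bound over the runs gives failure probability at most d^O(1)·n⁶ε⁻²·2^(−d/2). The implied constants do not depend on c, so this is at most ε/10 for large c. ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** Build a weighted tree. Its root has d children, the level-h alignments

$$(-j2^h,\;2G-j2^h),\qquad 0\le j<d,$$

each with edge weight 1/d. Every alignment at a positive level has its children from Lemma 3(a), with edge weights β_j and without relocation. Define D(root) as the average cost of its children. Then D at every internal node is the weighted average of D over its children.

A walk that follows the edge weights ends at a leaf (V, 2G+V). Here V is distributed as T_h − j2^h with j uniform, so |V| < G. The variable T_h lies in [0,G) and is uniform modulo 2^h. Thus Pr[V = x] = 1/G for every 0 ≤ x < N. For every other possible value of V, both symbols of the leaf are blank. Consequently

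$$D(\text{root})=\tau+\Delta/G\le(1+\Delta)/G .$$

We now use importance sampling along the tree, in the manner of [JVV86]. A *descent* starts at the root with λ = G. At a node with children v_j and edge weights π_j, it does the following.

- Compute U_j = Estimate(v_j) for every j, and put Ū = Σ π_jU_j.
- Move to v_j with probability π_jU_j/Ū.
- Multiply λ by Ū/U_j.

At the leaf (x, 2G+x), the descent outputs λφ(x) if x is a mismatch, and 0 otherwise.

For the analysis, replace any incorrect or aborted answer of Estimate by the true cost. Over O(ε⁻²) descents, Proposition 9 shows that this changes the execution with probability at most ε/10.

Give each leaf the value φ(x) if x is a mismatch and 0 otherwise. Let Φ(v) be the average of these values below v, under the edge weights. For any positive numbers U_j, one step of the descent preserves the expectation of λΦ(v). So, conditionally on all earlier descents, the output has mean

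$$G\,\Phi(\text{root})=\sum_{x:\,X[x]\ne Y[x]}\varphi(x).$$

A step from v to v_j multiplies λ by at most e^(2θ)D(v)/D(v_j). These ratios telescope. A mismatch leaf has cost at least 1, so at such a leaf

$$\lambda\le G\,e^{2\theta(h+1)}D(\text{root})\le2(1+\Delta)\le4\Delta.\tag{5}$$

The outputs are therefore uncorrelated, have the required mean, and lie in [0,4Δ]. By Chebyshev's inequality, the average of O(ε⁻²) outputs has error at most εΔ/2 with probability at least 9/10. Rounding each output down to a multiple of τ keeps all numbers short and adds error at most εΔ/2. If Δ = 0, every output is zero.

There are O(d²ε⁻²) calls to Estimate, so Proposition 9 gives the running time. Taking φ = 1 estimates Δ. ∎

As usual, taking medians of independent repetitions makes the failure probability exponentially small.

**Proof of Corollary 2.** (a) At most n letters occur. Let Ψ be the desired sum. For each of the at most n² positive values r of ρ, identify letters that are connected by steps of length less than r. Let Δ_r be the Hamming distance after this identification. Letters that remain distinct are at distance at least r, so r^α Δ_r ≤ Ψ.

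Assign each mismatch x to the largest r for which X[x] and Y[x] remain distinct. These two letters are then connected by steps of length at most r, so their distance is at most nr.

For each r, apply Theorem 1 to the identified strings with accuracy ε/n^(α+2). Use φ(x) = (ρ(X[x],Y[x])/(nr))^α if x is assigned to r, and φ(x) = 0 otherwise. Multiply the answers by (nr)^α and add them. The total error is at most

$$\sum_r\varepsilon n^{-2}r^\alpha\Delta_r\le\varepsilon\Psi .$$

(b) First compute Δ′ ∈ [Δ,2Δ], with failure probability at most ε/10. Then perform descents, and accept a mismatch leaf with probability λ/(4Δ′). This is at most 1 by (5).

Apply the mean computation above with φ the indicator of a single position. It shows that, conditionally on the past, each mismatch is accepted with probability exactly 1/(4Δ′). So a descent succeeds with probability at least 1/8, and the first accepted mismatch is uniform. Stopping after O(log(1/ε)) descents keeps the total variation error, including all failure events, below ε. ∎

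## References

- **[ABBK17]** A. Abboud, A. Backurs, K. Bringmann, M. Künnemann. Fine-grained complexity of analyzing compressed data: quantifying improvements over decompress-and-solve. FOCS 2017. arXiv:1803.00796.
- **[AKK+20]** T. Ahle, M. Kapralov, J. Knudsen, R. Pagh, A. Velingker, D. Woodruff, A. Zandieh. Oblivious sketching of high-degree polynomial kernels. SODA 2020.
- **[BCFM26]** A. Bhattacharyya, G. Cormode, Y. Fu, K. Meel. Total variation distance estimation through domain reduction. arXiv:2609.18707.
- **[GKLS22]** A. Ganesh, T. Kociumaka, A. Lincoln, B. Saha. How compression and approximation affect efficiency in string distance measures. SODA 2022. arXiv:2112.05836.
- **[HNGN26]** M. Heddes, I. Nunes, T. Givargis, A. Nicolau. Approximating tensor network contraction with sketches. arXiv:2603.07387.
- **[JVV86]** M. Jerrum, L. Valiant, V. Vazirani. Random generation of combinatorial structures from a uniform distribution. Theoretical Computer Science 43, 1986.
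- **[KP18]** D. Kempa, N. Prezza. At the roots of dictionary compression: string attractors. STOC 2018.
- **[Lif06]** Y. Lifshits. Solving classical string problems on compressed texts. arXiv:cs/0604058.
- **[Lif07]** Y. Lifshits. Processing compressed texts: a tractability border. CPM 2007.
- **[LR99]** T. Leighton, S. Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. Journal of the ACM 46, 1999.
- **[MSU97]** K. Mehlhorn, R. Sundar, C. Uhrig. Maintaining dynamic sequences under equality tests in polylogarithmic time. Algorithmica 17, 1997.
- **[Pla94]** W. Plandowski. Testing equivalence of morphisms on context-free languages. ESA 1994.
- **[Ryt03]** W. Rytter. Application of Lempel–Ziv factorization to the approximation of grammar-based compression. Theoretical Computer Science 302, 2003.
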